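\documentclass[12pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\spinc}{\mathrm{Spin}^c}
\newcommand{\spinct}{\mathfrak{t}}
\newcommand{\spincs}{\mathfrak{s}}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Rational homology spheres and torsion in cobordism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a unique factorization theorem for Heegaard Floer correction terms.
We deduce that a Witt class of linking forms comes from a torsion element of
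the rational homology cobordism group if and only if its order is at most two.
As further applications we split $\zz^\infty\oplus(\zz/2)^\infty$ off the
concordance group of topologically slice knots, and show that lens spaces
generate a direct summand of the rational homology cobordism group.
\end{abstract}

\section{Introduction}
\label{intro}

Let $Y$ be an oriented rational homology three-sphere, and write
$d(Y,\spinct)$ for the correction terms of Ozsv\'ath and Szab\'o \cite{os4}.
Owens and Strle \cite{ows} obstruct definite fillings of $Y$ by examining these
numbers on the coset of $\spinc$ structures that extend over the filling. In
particular \cite[Lemma 2.1 and Proposition 4.1]{ows}, if $Y$ bounds a smooth
rational homology ball, then there are a subgroup $M\subset H^2(Y;\zz)$ with
$|M|^2=|H^2(Y;\zz)|$ and a $\spinc$ structure $\spinct_0$ such that
\begin{equation}
\label{eqn:ball}
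d(Y,\spinct_0+x)=0\quad\text{for all }x\in M.
\end{equation}

Denote by $\Theta$ the smooth rational homology cobordism group. The linking
form maps $\Theta$ onto the Witt group
$W(\qq/\zz)\cong(\zz/2)^\infty\oplus(\zz/4)^\infty$. Manifolds whose linking
form has order four are the natural candidates for torsion in $\Theta$ of order
other than two, and our problem is to decide whether any of them is torsion.
For branched double covers of knots this was studied by Livingston and Naik, in
connection with Gordon's question on torsion in the concordance group
\cite[Problem 1.32]{k}. Using Casson-Gordon invariants, they proved that a knot
has infinite order if, for a prime $p\equiv3\pmod4$, the $p$-primary homology
of the cover is cyclic of order an odd power of $p$ \cite{ln1,ln2}.
Jabuka-Naik \cite{jn} and Grigsby-Ruberman-Strle \cite{grs} applied
(\ref{eqn:ball}) to multiples of a manifold, and settled many examples by
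computing their correction terms. The difficulty in general is that one must
control every possible $M$ for every multiple of $Y$.

In this paper we do so by applying the Fourier transform to (\ref{eqn:ball}).
It turns out that, after an evident reduction, the correction terms of a
connected sum can satisfy (\ref{eqn:ball}) only by splitting into pieces that
cancel in pairs. This turns the obstruction into a homomorphism from $\Theta$
to a direct sum of copies of $\zz$ and $\zz/2$ (Theorem \ref{thm:basis}), and
solves the problem: \emph{the image of the torsion subgroup of $\Theta$ in
$W(\qq/\zz)$ consists exactly of the elements of order at most two} (Theorem
\ref{thm:torsion}). Thus $Y$ has infinite order whenever $|H_1(Y;\zz)|$ is not
a sum of two squares. We do not decide whether $\Theta$ has torsion of order
greater than two lying over the remaining Witt classes.

The same homomorphism produces direct summands. Let $\calc$ be the smooth
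concordance group, $\calt$ the subgroup of topologically slice knots, and
$\calt_\Delta\subset\calt$ the subgroup of knots with Alexander polynomial one.
It is known that $\calt$ has a $\zz^\infty$ summand \cite{h,oss}, and that
$\calt$ and $\calt/\calt_\Delta$ contain subgroups isomorphic to $\zz^\infty$
\cite{hlr} and to $(\zz/2)^\infty$ \cite{hkl}. We show that both groups have a
\emph{summand} isomorphic to $\zz^\infty\oplus(\zz/2)^\infty$ (Theorem
\ref{thm:topslice}). To our knowledge no torsion summand of $\calt$ was known.

Finally, Lisca \cite{l2} determined the subgroup of $\Theta$ generated by lens
spaces, and Aceto, Celoria and Park \cite{acp} showed that it meets the
subgroup of integer homology spheres trivially. We prove that it has a
complement containing all integer homology spheres (Theorem \ref{thm:lens}).
We also show that concordant positive alternating knots are mutants (Theorem
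\ref{thm:alt}); it was known that a concordance class contains only finitely
many positive knots \cite{bdl}.

\section{Correction terms up to cobordism}
\label{sec:algebra}

In this section we form a group out of the functions $d(Y,\cdot\,)$ and find a
basis for it.

\begin{definition}
A \emph{correction function} is a pair $D=(H,d)$, where $H$ is a finite abelian
group and $d\colon H\to\qq$ is a function for which
$$b(x,y)=\tfrac12\big(d(x+y)-d(x)-d(y)+d(0)\big)\in\qq/\zz$$
is a nonsingular bilinear form. Its \emph{size} is $|H|$. An
\emph{isomorphism} is an affine isomorphism of groups which preserves the
functions up to an additive constant. We call $D$ \emph{metabolic} if $d$ is
constant on a coset of a subgroup $M$ with $|M|^2=|H|$.
\end{definition}

We set $-D=(H,-d)$, and let $D\oplus D'$ be the function $d(x)+d'(x')$ on
$H\oplus H'$. Bilinearity gives
\begin{equation}
\label{eqn:diff}
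\tfrac12\big(d(s+x)-d(s)\big)-\tfrac12\big(d(t+x)-d(t)\big)\equiv b(s-t,x)
\pmod 1.
\end{equation}
This has three consequences. Every translate of $d$ has the same form $b$, so
$d$ may equally be given on an affine space over $H$. No nonzero translation
leaves $d$ invariant. Lastly, a subgroup $M$ as in the definition satisfies
$M=M^\perp$.

The following is the usual cancellation argument for Witt groups, adapted to
cosets.

\begin{lemma}
\label{lem:cancel}
If $D\oplus E$ and $E$ are metabolic, then so is $D$.
\end{lemma}

\begin{proof}
Write $D=(H,d)$ and $E=(G,e)$. Let $d+e$ be constant on $(s,t)+M$ and let $e$
be constant on $t'+P$, where $M=M^\perp$ and $P=P^\perp$. Put $N=M\cap G$. An
element of $G$ is orthogonal to $M$ exactly when it lies in $N$, so the
projection of $M$ to $G$ is $N^\perp$. Since $e$ is constant on $t+N$ and on
$t'+P$, equation (\ref{eqn:diff}) gives
$$t-t'\in(N\cap P)^\perp=N^\perp+P.$$
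We may therefore choose the coset representatives so that $t=t'$.

Let $M'$ be the projection of $M\cap(H\oplus P)$ to $H$. Then $d$ is constant
on $s+M'$. Moreover $x\in H$ is orthogonal to $M'$ if and only if
$$(x,0)\in\big(M\cap(H\oplus P)\big)^\perp=M+(0\oplus P),$$
that is, if and only if $x\in M'$. Hence $|M'|^2=|H|$.
\end{proof}

Call $D$ and $D'$ equivalent if $D\oplus-D'$ is metabolic. The diagonal shows
that this relation is reflexive, and Lemma \ref{lem:cancel} shows that it is
transitive. The classes form an abelian group $\cald$, in which $[D]=0$ if and
only if $D$ is metabolic.

For a rational homology sphere $Y$, let $D(Y)$ be the function $d(Y,\cdot\,)$
on the affine $H^2(Y;\zz)$ space $\spinc(Y)$. If $X$ is a simply connected
four-manifold with boundary $Y$, then
$$d(Y,\spincs|_Y)\equiv\frac{c_1(\spincs)^2-\sigma(X)}{4}\pmod 2$$
by \cite[Theorem 1.2]{os4}. So $D(Y)$ is a correction function, and $b$ is the
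linking form up to an overall sign. Correction terms add under connected sum
and change sign with the orientation \cite{os4}. By (\ref{eqn:ball}) we obtain
a homomorphism
$$\Phi\colon\Theta\to\cald,\qquad \Phi(Y)=[D(Y)],$$
which vanishes on integer homology spheres. For a knot $K$ with branched double
cover $\Sigma(K)$ we write $D(K)=D(\Sigma(K))$ and $\Phi(K)=[D(K)]$. This
defines a homomorphism on $\calc$.

Suppose that $N\subset N^\perp$ is a subgroup of $H$, and that the restriction
of $d$ to some coset $s+N^\perp$ is invariant under $N$. Then $x\mapsto d(s+x)$
descends to a correction function $D'$ on $N^\perp/N$, which we call a
\emph{reduction} of $D$ by $N$. The graph of the projection
$N^\perp\to N^\perp/N$ shows that $[D]=[D']$.

\begin{definition}
A correction function is \emph{reduced} if it has no reduction by a nonzero
subgroup. It is \emph{indecomposable} if it is not isomorphic to a sum of two
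correction functions of size greater than one. It is \emph{prime} if it is
reduced, indecomposable and of size greater than one.
\end{definition}

By induction on the size, the prime functions generate $\cald$. Note that a
function of squarefree size is reduced, since $|N|^2$ divides $|H|$. The next
proposition is the main step.

\begin{proposition}
\label{prop:pairs}
Let $D_1,\ldots,D_n$ be reduced, and suppose that $D_1\oplus\cdots\oplus D_n$
is metabolic. Then there are decompositions
$$D_i\cong\bigoplus_{j\ne i}D_{ij}\qquad\text{with}\qquad D_{ij}\cong-D_{ji}.$$
\end{proposition}

\begin{proof}
Write $D_i=(H_i,d_i)$, and let $\pi_i$ be the projection of $\bigoplus H_j$ to
$H_i$. After translating the $d_i$ we may assume that $\sum d_i\circ\pi_i$ is
constant on a subgroup $M=M^\perp$. Put $N_i=M\cap H_i$, so that
$N_i\subset\pi_i(M)=N_i^\perp$. Comparing the values at $m$ and $m+\nu$, for
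$m\in M$ and $\nu\in N_i$, shows that $d_i$ is invariant under $N_i$ on
$N_i^\perp$. As $D_i$ is reduced,
\begin{equation}
\label{eqn:meet}
M\cap H_i=0\quad\text{for all }i.
\end{equation}

For $i\ne j$ let $M_{ij}=M\cap(H_i\oplus H_j)$ and $H_{ij}=\pi_i(M_{ij})$. By
(\ref{eqn:meet}), $M_{ij}$ is the graph of an isomorphism
$\phi_{ij}\colon H_{ij}\to H_{ji}$. If $i,j,k$ are distinct, the pairing
between $M_{ij}$ and $M_{ik}$ vanishes and involves only the components in
$H_i$. Hence $H_{ij}\perp H_{ik}$.

Now expand each function in characters:
$$d_i(x)=\sum_{\xi\in H_i}c_i(\xi)\,\chi_\xi(x),\qquad
\chi_\xi(x)=\exp\big(2\pi\sqrt{-1}\,b(\xi,x)\big).$$
Let $S_i$ be the set of nonzero $\xi$ with $c_i(\xi)\neq0$. Translation by an
element orthogonal to $S_i$ leaves $d_i$ invariant, so such an element is zero.
Therefore $S_i$ generates $H_i$.

For $\xi\in H_i$ and $\xi'\in H_j$, the characters $\chi_\xi\circ\pi_i$ and
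$\chi_{\xi'}\circ\pi_j$ agree on $M$ if and only if $\xi-\xi'\in M^\perp=M$.
Take $\xi\in S_i$. By (\ref{eqn:meet}) it gives a nontrivial character of $M$,
and no other element of $H_i$ gives the same one. This character has
coefficient zero in the constant function $\sum d_j\circ\pi_j$ on $M$, so it
must also be given by some $\xi'\in H_j$ with $j\neq i$. Then
$\xi-\xi'\in M_{ij}$, and we conclude that
$$S_i\subset\bigcup_{j\ne i}H_{ij}.$$

The mutually orthogonal subgroups $H_{ij}$ thus generate $H_i$. Since the form
on $H_i$ is nonsingular, their sum is direct and the form on each is
nonsingular. Every character that occurs in $d_i$ depends on at most one
component of this direct sum. Hence $D_i\cong\bigoplus_j D_{ij}$, where
$D_{ij}$ is the restriction of $d_i$ to $H_{ij}$. Finally,
$d_i(x)+d_j(\phi_{ij}(x))$ is constant on $H_{ij}$ because $M_{ij}\subset M$.
So $\phi_{ij}$ is an isomorphism from $D_{ij}$ to $-D_{ji}$.
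\end{proof}

\begin{theorem}
\label{thm:basis}
Choose one representative $P$ from each pair $\{P,-P\}$ of isomorphism classes
of prime correction functions. Then
$$\cald=\bigoplus_{P\not\cong-P}\zz\,[P]\ \oplus\
\bigoplus_{P\cong-P}(\zz/2)\,[P].$$
\end{theorem}

\begin{proof}
We must show that every relation among primes follows from the relations
$[P]+[-P]=0$. Using these, any relation can be written as
$[D_1]+\cdots+[D_n]=0$ with each $D_i$ prime. Apply Proposition
\ref{prop:pairs}. Since $D_i$ is indecomposable, there is exactly one $j\neq i$
for which $D_{ij}$ has size greater than one. This matches the indices in pairs
$\{i,j\}$ with $D_i\cong-D_j$.
\end{proof}

\begin{remark}
It follows that if the $n$-fold connected sum of $Y$ satisfies
(\ref{eqn:ball}), then $D(Y)$ is metabolic for $n$ odd, and $D(Y\#Y)$ is
metabolic for $n$ even. A single finite computation can therefore obstruct all
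multiples of $Y$.
\end{remark}

\section{Application to torsion}
\label{sec:torsion}

Recall from \cite[Chapter IV]{mh} that $W(\qq/\zz)\cong\bigoplus_pW(\ff_p)$.
The group $W(\ff_p)$ is $\zz/2$ for $p=2$, is $\zz/2\oplus\zz/2$ for
$p\equiv1\pmod4$, and is $\zz/4$ for $p\equiv3\pmod4$. In the last case the
generators are the classes of odd rank. For a linking form on $H$, the rank of
the component at $p$ has the parity of the exponent of $p$ in $|H|$. The class
of the linking form presented by a symmetric integer matrix depends only on the
rational congruence class of the matrix.

\begin{theorem}
\label{thm:torsion}
For $w\in W(\qq/\zz)$ the following are equivalent:
\begin{itemize}
\item[(1)] $w$ is represented by a rational homology sphere with an
orientation-reversing self-diffeomorphism;
\item[(2)] $w$ is represented by an element of finite order in $\Theta$;
\item[(3)] $w$ is represented by a rational homology sphere, a positive
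multiple of which is rational homology cobordant to an integer homology sphere;
\item[(4)] $2w=0$.
\end{itemize}
\end{theorem}

\begin{proof}
Clearly (1) implies (2) and (2) implies (3). If $Y$ is as in (3), then
$\Phi(Y)$ has finite order, so $2\Phi(Y)=0$ by Theorem \ref{thm:basis}. Then
$D(Y)\oplus D(Y)$ is metabolic, and hence so is its bilinear form. This gives
(4).

It remains to show that (4) implies (1). The classes satisfying (1) are closed
under addition, so it is enough to realize generators of the subgroup of
elements of order at most two.

Consider the orientation-reversing map $\varphi(x,y,z)=(y,-x,-z)$ of
$S^3=\mathbb{R}^3\cup\{\infty\}$. It has order four and acts freely off the
$z$-axis. Let $K_1$ be an oriented unit circle in the $xz$-plane centred at
$(0,0,2)$, and let $K_2=\varphi(K_1)$. Then $\varphi(K_2)$ is $K_1$ with its
orientation reversed. Join $K_1$ to $K_2$ by a generic arc, whose four images
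are disjoint. Given an integer $\beta$, clasp the two components in a
neighbourhood of the arc so as to change the linking number by $\beta$, and
transport this change to the other three arcs by $\varphi$. The map $\varphi$
reverses the orientation of space and of exactly one of the two strands, so all
four changes contribute $\beta$. We obtain a link with linking number $4\beta$
whose components are exchanged by $\varphi$.

For $\alpha\neq0$, surgery with framings $4\alpha$ and $-4\alpha$ gives a
rational homology sphere to which $\varphi$ extends. The linking matrix is
rationally congruent to the diagonal form
$\langle\alpha,-\alpha(\alpha^2+\beta^2)\rangle$. If
$\ell=\alpha_0^2+\beta_0^2$ is a prime and $t$ is a positive integer, then
$(\alpha,\beta)=t\alpha_0(\alpha_0,\beta_0)$ gives $\langle t,-t\ell\rangle$.
We make three choices.

Taking $t=1$ realizes a class of rank one in $W(\ff_\ell)$, for $\ell=2$ and
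for each $\ell\equiv1\pmod4$. Next take $t=2$ and $\ell\equiv5\pmod8$. The
component at $2$ vanishes, and since $2$ is not a square modulo $\ell$ we get
the other class of rank one. So all of $W(\ff_\ell)$ is realized for
$\ell\equiv5\pmod8$. Finally let $t=p$ be an odd prime, and use Dirichlet's
theorem to choose $\ell\equiv5\pmod8$ which is a nonresidue modulo $p$. The
component at $p$ is the anisotropic plane, the only nonzero class of even rank
in $W(\ff_p)$. The one other component is at $\ell$ and is already realized.
These classes generate all elements of order at most two.
\end{proof}

\begin{corollary}
If $|H_1(Y;\zz)|$ is not a sum of two squares, then $Y$ has infinite order in
$\Theta$, and also in the quotient of $\Theta$ by the integer homology spheres.
\end{corollary}

\begin{proof}
Some prime $p\equiv3\pmod4$ has odd exponent in $|H_1(Y;\zz)|$, so the linking
form has order four.
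\end{proof}

\section{Application to topologically slice knots}
\label{sec:knots}

In this section we construct a summand of $\calc$ inside $\calt$. We recall the
formulas that we need, and then treat the free and torsion generators in turn.

\subsection{The correction term for surgeries}

We orient $L(p,q)$ as $p/q$ surgery on the unknot $U$; this is opposite to the
convention of \cite{ows}. By \cite[Proposition 4.8]{os4} there is an affine
labelling of its $\spinc$ structures by $\zz/p$ for which
\begin{equation}
\label{eqn:lens}
d(L(p,q),i)=\frac{(2i+1-p-q)^2}{4pq}-\frac14-d(L(q,r),j),\qquad 0\le i<p+q.
\end{equation}
Here $r$ and $j$ are the residues of $p$ and $i$ modulo $q$. In particular
\begin{equation}
\label{eqn:step}
d(L(p,q),i+q)-d(L(p,q),i)=\frac{2i+1-p}{p},\qquad 0\le i<p.
\end{equation}
The next lemma rests on the known relation between these numbers and
Reidemeister torsion (see \cite{n}).

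\begin{lemma}
\label{lem:lens}
The function $D(L(p,q))$ is indecomposable, and it determines $L(p,q)$ up to
orientation-preserving diffeomorphism.
\end{lemma}

\begin{proof}
Let $\zeta\ne1$ be a $p$th root of unity. Multiplying (\ref{eqn:step}) by
$\zeta^i$ and summing gives
$$\sum_i d(L(p,q),i)\,\zeta^i=\frac{2}{(\zeta-1)(\zeta^{-q}-1)}\ne0.$$
The Fourier coefficient of a direct sum vanishes at any character which is
nontrivial on both summands. This proves indecomposability.

An isomorphism with $D(L(p,q'))$ gives a unit $u$ modulo $p$ and an integer $t$
such that
$$(\zeta-1)(\zeta^{-q}-1)=\zeta^t(\zeta^u-1)(\zeta^{-uq'}-1)$$
for all $\zeta\neq1$. By Franz's independence lemma, applied as in the
classification of lens spaces \cite[\S12]{mi}, the pair $(u,uq')$ is
$(\epsilon_1,\epsilon_2q)$ or $(\epsilon_1q,\epsilon_2)$ for some signs
$\epsilon_1,\epsilon_2$. The identity becomes
$\epsilon_1\epsilon_2\zeta^{t'}=1$ for some $t'$. If $p>2$, comparing a
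primitive $\zeta$ with $\zeta^2$ gives $\epsilon_1=\epsilon_2$, so
$q'\equiv q^{\pm1}\pmod p$. For $p\le2$ there is nothing to prove.
\end{proof}

For any knot $A$ and $p,q>0$, Ni and Wu \cite[Proposition 1.6]{nw} show that
\begin{equation}
\label{eqn:nw}
d(S^3_{p/q}(A),i)=d(L(p,q),i)
-2\max\{V_{\lfloor i/q\rfloor},V_{\lfloor(p+q-1-i)/q\rfloor}\}
\end{equation}
for $0\le i<p$. The $V_k$ are nonnegative integers depending on $A$. They
vanish when $k$ is at least the genus of $A$, and $V_0>0$ if $\tau(A)>0$
\cite{hw}.

From now on $J$ is the untwisted positive Whitehead double of the right-handed
trefoil. It is topologically slice \cite{fq}, has genus one and $\tau(J)=1$
\cite{liv}, and is unknotted by changing one positive crossing. We put
$A=J\#J^r$, where $J^r$ is the reverse of $J$. Then $V_0\ge1$ and $V_2=0$.

\subsection{Knots of infinite order}

For a prime $p\ge7$ with $p\equiv3\pmod4$, let $K_p=J_{2,p}\#-T_{2,p}$, where
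$J_{2,p}$ is the $(2,p)$ cable of $J$. This knot is topologically slice. The
branched double covers of $J_{2,p}$ and $T_{2,p}$ are $S^3_p(A)$ and $L(p,1)$
(see \cite{ak}). Denote their correction functions by $P_p$ and $P_p'$. Both
have size $p$, so both are prime, and
$$\Phi(K_p)=[P_p]-[P_p'].$$

\begin{lemma}
\label{lem:free}
The four functions $\pm P_p$, $\pm P_p'$ are pairwise nonisomorphic.
\end{lemma}

\begin{proof}
By (\ref{eqn:nw}), $P_p$ and $P_p'$ are even functions on $\zz/p$ which differ
by the even integers $2V_{\min(i,p-i)}$. So they have the same form $b$. This
form is not isomorphic to $-b$, as $-1$ is not a square modulo $p$. It remains
to exclude an isomorphism from $P_p'$ to $P_p$. It would preserve $b$, and so
have the form $i\mapsto\pm i+t$. Then $P_p$ would be symmetric about both $0$
and $t$, hence invariant under translation by $2t$, which forces $t=0$. But
$V_{\min(i,p-i)}$ is not constant.
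\end{proof}

\subsection{Knots of order two}

We use a construction of Hedden, Kim and Livingston \cite{hkl}. For a knot $C$,
let $K_{C,n}$ be the boundary of the plumbing of two annuli with cores $C$ and
$-C$ and framings $n$ and $-n$. This knot is negative amphichiral. Its branched
double cover is surgery on a Hopf link with framings $2n$ and $-2n$, with
$C\#C^r$ tied into the first component and its mirror image tied into the
second \cite{hkl,ak}. Since $K_{J,n}$ is topologically concordant to $K_{U,n}$,
the knot
$$R_n=K_{J,n}\#K_{U,n}$$
is topologically slice, and it has order at most two in $\calc$. Put $a=2n$,
$Y_n=\Sigma(K_{J,n})$ and $L_n=\Sigma(K_{U,n})=L(a^2+1,a)$.

\begin{lemma}
\label{lem:two}
For all sufficiently large $n$, $D(Y_n)$ is not isomorphic to $D(L_n)$.
\end{lemma}

\begin{proof}
Let $\mu(Y)$ be the largest correction term of $Y$. Both $Y_n$ and $L_n$ admit
orientation-reversing diffeomorphisms, so for each of them the smallest
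correction term is $-\mu$. An isomorphism would therefore give
$\mu(Y_n)=\mu(L_n)$. We estimate the two sides.

Let $q$ be $a$ or $a-8$, and let $p=aq+1$. For $0\le i<p$ write $i=kq+j$ with
$0\le j<q$, and put $\theta=1-2j/q$. Then $0\le k\le a$, and (\ref{eqn:lens})
gives
$$d(L(p,q),i)=\frac{(a-2k+\theta)^2}{4(a+1/q)}-\frac{q\theta^2}{4}
\le\frac{(a-2k)^2}{4a}+\frac1{4a}+\frac1{4q}.$$
Here we used $|\theta|/2-q\theta^2/4\le1/(4q)$. Taking $q=a$ and $k=\theta=0$
in the equality shows that $\mu(L_n)\ge a/4-O(1/a)$.

Now take $q=a-8$ and $Y'=S^3_{p/q}(A)$. For $0<k<a$ the bound above is at most
$a/4-1+O(1/a)$. For $k=a$ we have $\theta=1$, and the value is at most
$(a-q)/4=2$. For $k=0$, formula (\ref{eqn:nw}) lowers the value by at least
$2$. Hence
$$\mu(Y')\le a/4-1+O(1/a).$$
It now suffices to prove that $\mu(Y_n)\le\mu(Y')+O(1/a)$.

The second component of the surgery link for $Y_n$ is unknotted by changing two
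negative crossings. Encircle each of them by a $(-1)$-framed unknot which has
linking number $2$ with that component. Blowing down these unknots changes the
crossings and raises the framing from $-a$ to $-a+8$. The corresponding
two-handles therefore form a cobordism $W$ from $Y_n$ to $Y'$. Let $X$ be the
trace of the surgery giving $Y_n$, and set
$$Q_q=\begin{pmatrix}a&1\\1&-q\end{pmatrix},\qquad
Q_q^{-1}(x,y)=\frac{qx^2+2xy-ay^2}{aq+1}.$$
The intersection form of $X$ is $Q_a$. Adding twice each of the two new basis
vectors to the second one identifies the form of $X\cup W$ with
$Q_{a-8}\oplus\langle-1,-1\rangle$. Thus $W$ has $b_2=2$ and signature $-2$, so
it is negative definite.

Each $\spinct\in\spinc(Y_n)$ is represented on $X$ by a characteristic covector
$(x,y)$ in the parallelogram $Q_a([-1,1]^2)$. Its entries are even, so
$|x|,|y|\le a$. Extend it by the values $\pm1$ on the new handles. In the new
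basis it is $(x,y',\pm1,\pm1)$, and we can arrange that $y'$ is any of $y-4$,
$y$, $y+4$. The inequality
$c_1(\spincs)^2+b_2(W)\le4d(Y',\spincs|_{Y'})-4d(Y_n,\spincs|_{Y_n})$, which
follows from \cite[Theorem 9.6]{os4}, gives
\begin{align*}
4d(Y_n,\spinct)&\le4\mu(Y')+Q_a^{-1}(x,y)-Q_{a-8}^{-1}(x,y')\\
&=4\mu(Y')+\frac{y'^2}{a-8}-\frac{y^2}{a}+O(1/a),
\end{align*}
uniformly in $x$ and $y$. If $|y|<4$ take $y'=y$. Otherwise take $|y'|=|y|-4$,
for which
$$\frac{y'^2}{a-8}-\frac{y^2}{a}=\frac{8|y|(|y|-a)+16a}{a(a-8)}
\le\frac{16}{a-8}.$$
In both cases $d(Y_n,\spinct)\le\mu(Y')+O(1/a)$.
\end{proof}

Let $\mathcal{N}$ be the set of $n$ for which the conclusion of Lemma
\ref{lem:two} holds and $4n^2+1$ is squarefree. This set is infinite. Indeed,
the number of $n\le x$ with $4n^2+1$ not squarefree is at most
$\sum(2x/\ell^2+2)$, summed over primes $5\le\ell\le2x+1$, and this is at most
$x/2+o(x)$.

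\begin{theorem}
\label{thm:topslice}
The topologically slice knots $K_p$ and $R_n$ ($n\in\mathcal{N}$) generate a
direct summand $G\cong\zz^\infty\oplus(\zz/2)^\infty$ of $\calc$. It has a
complement containing every knot of determinant one. In particular $G$ is a
summand of $\calt$, and it maps isomorphically onto a summand of
$\calt/\calt_\Delta$.
\end{theorem}

\begin{proof}
For $n\in\mathcal{N}$ the function $D(L_n)$ is prime, by Lemma \ref{lem:lens}
and because its size is squarefree. It is isomorphic to its negative. The
function $D(Y_n)$ is a sum of primes whose sizes have product $4n^2+1$, and by
Lemma \ref{lem:two} none of them is $D(L_n)$. Thus $[D(L_n)]$ has coefficient
one in $\Phi(R_n)$, and it has coefficient zero in $\Phi(R_m)$ for $m<n$. So
the $\Phi(R_n)$ are linearly independent in the torsion subgroup of $\cald$,
which is a vector space over $\ff_2$.

Use Theorem \ref{thm:basis} to define $\rho\colon\cald\to G$. On the torsion
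subgroup, take any linear map to the span of the $R_n$ which sends $\Phi(R_n)$
to $R_n$. On the free part, send $[P_p]$ to $K_p$ and the other basis elements
to zero. By Lemma \ref{lem:free} this is possible, and $\rho([P_p'])=0$. Then
$\rho\circ\Phi$ is a retraction of $\calc$ onto $G$ which vanishes on knots of
determinant one. Finally $G\cong\Phi(G)\cong\zz^\infty\oplus(\zz/2)^\infty$.
\end{proof}

\section{Examples}
\label{sec:examples}

In this section we use definite fillings to identify the prime factors for two
families of manifolds. A positive definite integral lattice $\Lambda$ has a
correction function $d_\Lambda$, defined on classes of characteristic covectors
modulo $2\Lambda$ by
$$d_\Lambda([c])=\max_{c'\in c+2\Lambda}\frac{\rk\Lambda-c'\cdot c'}{4}.$$
Here $x\in\Lambda^*/\Lambda$ acts by $c\mapsto c+2x$. The following use of
Elkies' theorem is due to Greene \cite{g1,g2}.

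\begin{lemma}
\label{lem:elkies}
Suppose that $d_\Lambda$ has the constant value $\delta$ on a coset of
$M\subset\Lambda^*/\Lambda$, where $|M|^2=\det\Lambda$. Then the preimage
$\Lambda_M$ of $M$ in $\Lambda^*$ is unimodular and $\delta\ge0$. If $\delta=0$
then $\Lambda_M\cong\zz^{\rk\Lambda}$.
\end{lemma}

\begin{proof}
Since $M=M^\perp$, the lattice $\Lambda_M$ is integral and unimodular. Let $c$
represent a point of the coset. Reducing $d_\Lambda$ modulo $2$ shows that
$c\cdot u+u\cdot u\in2\zz$ for all $u\in\Lambda_M$. So $c+2\Lambda_M$ is the
set of characteristic vectors of $\Lambda_M$, and their least norm is
$\rk\Lambda-4\delta$. By \cite{e} this norm is at most the rank, with equality
only for the standard lattice.
\end{proof}

\subsection{Lens spaces and two-bridge knots}

The manifolds $\pm L(p,q)$ bound negative definite linear plumbings. If
$\Lambda_\pm$ are the corresponding positive definite lattices, then
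$d(\pm L(p,q),\cdot\,)=d_{\Lambda_\pm}$ \cite[Corollary 1.5]{os6}. We need two
results of Lisca.
\begin{itemize}
\item[(L1)] If each of $\Lambda_\pm$ embeds in the standard lattice of its own
rank, then $L(p,q)$ bounds a rational homology ball, and for odd $p$ the
corresponding two-bridge knot is ribbon. This is the form in which the main
theorem of \cite{l1} is proved; see also \cite{g2}.
\item[(L2)] If $n\ge2$ and $0<k<m$ are coprime, then $L(m^2n,mnk+1)$ is
rational homology cobordant to $L(n,1)$, and for odd $mn$ the corresponding
two-bridge knots are concordant \cite{l2}.
\end{itemize}

\begin{proposition}
\label{prop:lens}
If $D(L(p,q))$ is not reduced, then $L(p,q)$ or $-L(p,q)$ satisfies the
hypothesis of (L1) or (L2).
\end{proposition}

\begin{proof}
Suppose there is a reduction by a subgroup of order $m>1$, and write $p=m^2n$.
If $n=1$, then $d$ has a constant value $\delta$ on a coset of that subgroup.
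Lemma \ref{lem:elkies} applied to $\Lambda_\pm$ gives $\pm\delta\ge0$. So
$\delta=0$ and both lattices embed.

Let $n\ge2$. There is an $s$ such that $d(i-mn)=d(i)$ whenever
$i\equiv s\pmod m$. Write $[y]$ for the residue of $y$ in $\{0,\ldots,p-1\}$.
By (\ref{eqn:step}),
$$d(i+qm)-d(i)=\frac{m(1-p)}{p}+\frac2p\sum_{x=0}^{m-1}[i+qx].$$
For $i\equiv s\pmod m$ the sum is therefore unchanged when $i$ is replaced by
$i-mn$. On the other hand this replacement changes it by
$$-p+p\cdot\#\{0\le x<m:[i+qx]<mn\}.$$
So the set on the right has exactly one element. Cut $\zz/p$ into blocks of $m$
consecutive residues, starting at $-s$. We have shown that any $n$ consecutive
blocks contain exactly one of the points $0,q,\ldots,(m-1)q$. The occupied
blocks thus occur with period $n$, and every gap between neighbouring points
lies strictly between $m(n-1)$ and $m(n+1)$.

Let $qu$ and $qw$ be the points following and preceding $0$, at distances $g$
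and $g'$, where $0<u,w<m$. By the three-gap theorem \cite{s}, $u+w\ge m$ and
exactly $u+w-m$ gaps have length $g+g'$. But the two neighbours of $0$ are $2n$
blocks apart, so $g+g'>m(2n-1)\ge m(n+1)$. Hence $u+w=m$, and
$g-g'\equiv qm\pmod p$. Since $|g-g'|<2m$ and $q$ is prime to $p$, we get
$q\equiv\pm1\pmod{mn}$.

Write $q\equiv\pm(mnk+1)\pmod p$ with $0\le k<m$. If $m$ divided $kx$ for some
$0<x<m$, then $qx\equiv\pm x$ would be at distance less than $m$ from $0$. This
is impossible, so $k$ is prime to $m$.
\end{proof}

\begin{theorem}
\label{thm:lens}
Lens spaces generate a direct summand of $\Theta$, with a complement containing
all integer homology spheres. Two-bridge knots generate a direct summand of
$\calc$, with a complement containing all knots of determinant one.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:lens} and induction on $p$, the subgroup of lens
spaces is generated by those $L\neq S^3$ for which $D(L)$ is reduced. By Lemma
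\ref{lem:lens} such a function is prime and determines $L$. In particular, if
$D(L)\cong-D(L)$ then $L\cong-L$, so that $2L=0$ in $\Theta$. By Theorem
\ref{thm:basis} there is a homomorphism $\rho\colon\cald\to\Theta$ sending each
of these $[D(L)]$ to $L$, and all other primes to zero. Then $\rho\circ\Phi$ is
the required retraction.

The argument for knots is the same, with $p$ odd, since two-bridge knots are
reversible and are determined by their branched double covers.
\end{proof}

\subsection{Positive alternating knots}

We call a knot \emph{positive alternating} if it has a reduced diagram which is
both positive and alternating. This class is closed under connected sum. The
Seifert graph $\Gamma$ of such a diagram is bipartite and is one of its Tait
graphs. Let $E$ be its edge set, and let $F,C\subset\zz^E$ be its lattices of
flows and cuts. Each is the orthogonal complement of the other, both have
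determinant $\det K$, and $F$ is even. The correction terms of $\Sigma(K)$ and
$-\Sigma(K)$ are $d_F$ and $d_C$ \cite{os8,g1}. For a second such knot $K'$ we
use the same letters with primes.

\begin{lemma}
\label{lem:alt}
Suppose that $d_F\oplus d_{C'}$, which is $D(K)\oplus-D(K')$, is metabolic with
respect to a subgroup $M$. Then there is an isometry
$(F\oplus C')_M\cong\zz^{E'}$ which is the standard inclusion on $C'$ and
carries $F$ onto $F'$. In particular $M$ meets both summands trivially.
\end{lemma}

\begin{proof}
The negative of the given function is $d_C\oplus d_{F'}$. Applying Lemma
\ref{lem:elkies} to both shows that $(F\oplus C')_M\cong\zz^r$, where
$r=\rk F+\rk C'$. The orthogonal complement of $C'$ in $\zz^r$ contains $F$
with odd index, so it is even. Hence no coordinate vanishes on $C'$.

The lattice $C'$ is generated by the coboundaries of the vertices of $\Gamma'$.
These vectors have sum zero, and their norms add up to $2|E'|$. Each coordinate
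of $\zz^r$ contributes at least $2$ to this total. So $r\le|E'|$, that is,
$\rk F\le\rk F'$. By symmetry the ranks are equal, and each coordinate has
exactly two nonzero entries, $1$ and $-1$. The vertex vectors thus form the
incidence matrix of a graph with the same Laplacian as $\Gamma'$, and this
graph must be $\Gamma'$. So the embedding of $C'$ is the standard one, and $F$
has finite index in $F'$. This gives $\det F\ge\det F'$. By symmetry equality
holds, so the index is one.
\end{proof}

\begin{theorem}
\label{thm:alt}
Concordant positive alternating knots are related by Conway mutations. Any
collection of prime positive alternating knots, no two of them so related, is a
basis of a free direct summand of $\calc$.
\end{theorem}

\begin{proof}
If $\Phi(K)=\Phi(K')$, then $F\cong F'$ by Lemma \ref{lem:alt}. The branched
double covers then have the same correction terms, which for alternating knots
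implies that they are mutants \cite[Theorem 1.1]{g1}.

We next show that $D(K)$ is reduced. A reduction by $N$ makes
$D(K)\oplus-D(K)$ metabolic with respect to
$\{(x,y)\in N^\perp\oplus N^\perp:x-y\in N\}$. This subgroup meets the first
summand in $N$, so $N=0$ by Lemma \ref{lem:alt}. Applying this to $K\#K'$ shows
that $D(K)\not\cong-D(K')$ for nontrivial $K$ and $K'$, including $K'=K$.

Now let $K$ be prime. Then $\Gamma$ is $2$-connected, so the lattice $F$ is
indecomposable \cite{bhn}. Suppose that $D(K)\cong D_1\oplus D_2$ with both
sizes greater than one. Exchanging the two copies of $D_2$ is an automorphism
of $D(K\#K)=D(K)\oplus D(K)$, and we apply Lemma \ref{lem:alt} to its graph
$M$. The resulting isometry of $F\oplus F$ preserves or exchanges the two
summands, by Eichler's theorem on unique decomposition of definite lattices
\cite[Chapter II]{mh}. So $M$ matches each copy of $D(K)$ with a single copy,
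which is a contradiction.

Thus $\Phi$ sends the given collection to part of a basis for the free part of
$\cald$ in Theorem \ref{thm:basis}. Projecting onto these basis elements gives
a retraction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{acp} P.~Aceto, D.~Celoria \& J.~Park. \textsl{Rational cobordisms and
integral homology}, Compos. Math. {\bf 156} 2020.
\bibitem{ak} S.~Akbulut \& R.~Kirby. \textsl{Branched covers of surfaces in
4-manifolds}, Math. Ann. {\bf 252} 1980.
\bibitem{bdl} S.~Baader, P.~Dehornoy \& L.~Liechti. \textsl{Signature and
concordance of positive knots}, Bull. London Math. Soc. {\bf 50} 2018.
\bibitem{bhn} R.~Bacher, P.~de la Harpe \& T.~Nagnibeda. \textsl{The lattice of
integral flows and the lattice of integral cuts on a finite graph}, Bull. Soc.
Math. France {\bf 125} 1997.
\bibitem{e} N.~D.~Elkies. \textsl{A characterization of the $\zz^n$ lattice},
Math. Res. Lett. {\bf 2} 1995.
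\bibitem{fq} M.~H.~Freedman \& F.~Quinn. \textsl{Topology of 4-manifolds},
Princeton Univ. Press, 1990.
\bibitem{g1} J.~E.~Greene. \textsl{Lattices, graphs, and Conway mutation},
Invent. Math. {\bf 192} 2013.
\bibitem{g2} J.~E.~Greene. \textsl{A note on applications of the $d$-invariant
and Donaldson's theorem}, arXiv:1512.08244.
\bibitem{grs} J.~E.~Grigsby, D.~Ruberman \& S.~Strle. \textsl{Knot concordance
and Heegaard Floer homology invariants in branched covers}, Geom. Topol.
{\bf 12} 2008.
\bibitem{hkl} M.~Hedden, S.-G.~Kim \& C.~Livingston. \textsl{Topologically
slice knots of smooth concordance order two}, J. Differential Geom. {\bf 102}
2016.
\bibitem{hlr} M.~Hedden, C.~Livingston \& D.~Ruberman. \textsl{Topologically
slice knots with nontrivial Alexander polynomial}, Adv. Math. {\bf 231} 2012.
\bibitem{h} J.~Hom. \textsl{An infinite-rank summand of topologically slice
knots}, Geom. Topol. {\bf 19} 2015.
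\bibitem{hw} J.~Hom \& Z.~Wu. \textsl{Four-ball genus bounds and a refinement
of the Ozsv\'ath-Szab\'o tau invariant}, J. Symplectic Geom. {\bf 14} 2016.
\bibitem{jn} S.~Jabuka \& S.~Naik. \textsl{Order in the concordance group and
Heegaard Floer homology}, Geom. Topol. {\bf 11} 2007.
\bibitem{k} R.~Kirby (ed.). \textsl{Problems in low-dimensional topology},
AMS/IP Stud. Adv. Math. {\bf 2.2}, 1997.
\bibitem{l1} P.~Lisca. \textsl{Lens spaces, rational balls and the ribbon
conjecture}, Geom. Topol. {\bf 11} 2007.
\bibitem{l2} P.~Lisca. \textsl{Sums of lens spaces bounding rational balls},
Algebr. Geom. Topol. {\bf 7} 2007.
\bibitem{liv} C.~Livingston. \textsl{Computations of the Ozsv\'ath-Szab\'o knot
concordance invariant}, Geom. Topol. {\bf 8} 2004.
\bibitem{ln1} C.~Livingston \& S.~Naik. \textsl{Obstructing four-torsion in the
classical knot concordance group}, J. Differential Geom. {\bf 51} 1999.
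\bibitem{ln2} C.~Livingston \& S.~Naik. \textsl{Knot concordance and torsion},
Asian J. Math. {\bf 5} 2001.
\bibitem{mi} J.~Milnor. \textsl{Whitehead torsion}, Bull. Amer. Math. Soc.
{\bf 72} 1966.
\bibitem{mh} J.~Milnor \& D.~Husemoller. \textsl{Symmetric bilinear forms},
Springer, 1973.
\bibitem{n} A.~N\'emethi. \textsl{On the Ozsv\'ath-Szab\'o invariant of
negative definite plumbed 3-manifolds}, Geom. Topol. {\bf 9} 2005.
\bibitem{nw} Y.~Ni \& Z.~Wu. \textsl{Cosmetic surgeries on knots in $S^3$},
J. Reine Angew. Math. {\bf 706} 2015.
\bibitem{ows} B.~Owens \& S.~Strle. \textsl{Rational homology spheres and
four-ball genus}, math.GT/0308073, 2003.
\bibitem{oss} P.~Ozsv\'ath, A.~Stipsicz \& Z.~Szab\'o. \textsl{Concordance
homomorphisms from knot Floer homology}, Adv. Math. {\bf 315} 2017.
\bibitem{os4} P.~Ozsv\'ath \& Z.~Szab\'o. \textsl{Absolutely graded Floer
homologies and intersection forms for four-manifolds with boundary}, Adv. Math.
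{\bf 173} 2003.
\bibitem{os6} P.~Ozsv\'ath \& Z.~Szab\'o. \textsl{On the Floer homology of
plumbed three-manifolds}, Geom. Topol. {\bf 7} 2003.
\bibitem{os8} P.~Ozsv\'ath \& Z.~Szab\'o. \textsl{On the Heegaard Floer
homology of branched double-covers}, Adv. Math. {\bf 194} 2005.
\bibitem{s} V.~T.~S\'os. \textsl{On the distribution mod 1 of the sequence
$n\alpha$}, Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math. {\bf 1} 1958.
\end{thebibliography}

\end{document}
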